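\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{times}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pg}[thm]{}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\ML}{\mathcal{ML}}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Periods along simple closed geodesics}
\author{Claude}
\date{Autonomous unpublished manuscript}

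\begin{document}

\begin{abstract}
By a theorem of Guillemin and Kazhdan, a smooth function on a closed hyperbolic surface is determined by its integrals over all closed geodesics. The simple closed geodesics do not suffice, since their union is nowhere dense.

We show that they do suffice for Maass forms on finite area surfaces of positive genus, and for real-analytic functions on closed surfaces. The only exceptions are the functions that are odd under the hyperelliptic involution in the types $(1,1)$, $(1,2)$ and $(2,0)$. The closed geodesics of an arbitrary non-elementary subgroup suffice without exception. Both results rest on a non-vanishing theorem for the periods along the iterated Dehn twists of one curve. In particular, a non-zero Maass form for the modular group has only finitely many vanishing periods on each branch of the Markov tree.
\end{abstract}

\maketitle
\tableofcontents

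\section*{Introduction}

\noindent
In 1980, Guillemin and Kazhdan (\cite{GK}) proved that a smooth function on a closed negatively curved surface is zero if its integral over every closed geodesic is zero. Five years later, Birman and Series (\cite{BS}) showed that the union of the simple closed geodesics of a closed hyperbolic surface is nowhere dense. The simple closed geodesics therefore miss the support of some bump function. This leaves the question whether they detect functions that cannot be localised, in particular automorphic forms.

We make the question precise. Let $\HH$ be the upper half plane and $\Delta$ its non-negative Laplacian. If $\gamma\in\PSL_2\RR$ is hyperbolic and $f$ is a continuous $\gamma$-invariant function on $\HH$, the \emph{period} of $f$ along $\gamma$ is
$$ P_f(\gamma)\ =\ \int_z^{\gamma z} f\,ds, $$
where we integrate along the axis of $\gamma$ with respect to arc length. Let $X=\Gamma\backslash\HH$ be an orientable hyperbolic surface of finite area and of type $(g,N)$, i.e.\ of genus $g$ with $N$ cusps. \emph{Which eigenfunctions of $\Delta$ on $X$ have period zero along every simple closed geodesic?}

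There is one evident source of examples. In the types $(1,1)$, $(1,2)$ and $(2,0)$, the hyperelliptic involution $h$ preserves every simple closed geodesic, so all these periods vanish if $f\circ h=-f$. We show that in positive genus there are no others.

Call a solution of $\Delta f=\lambda f$ a \emph{regular eigenfunction} if $\lambda\in\CC$ is none of the numbers $-2,-6,-12,\dotsc$. No growth condition is imposed. Maass cusp forms, Eisenstein series $E(z,s)$ with $s\notin\ZZ$ and holomorphic modular functions are examples. We prove the following statements.
\begin{enumerate}
\item Let $a,b$ be hyperbolic elements whose axes cross, let $\iota$ be the half-turn about the crossing point, and let $f$ be a regular eigenfunction invariant under $a$ and $b$. Unless $f\circ\iota=-f$, we have $P_f(a^nb)\neq0$ for all but finitely many $n$ (Theorem \ref{thm_twists}).
\item Let $g\geq1$. A regular eigenfunction on $X$ with period zero along all non-separating simple closed geodesics is odd under $h$ in the three types above, and is zero in all other types (Corollary \ref{cor_simple}).
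\item A regular eigenfunction that is invariant under a non-elementary Fuchsian group, and has period zero along all its hyperbolic elements, is zero (Theorem \ref{thm_thin}). The limit set of the group may have arbitrarily small dimension.
\item If $X$ is closed, then (2), and (3) for subgroups of $\Gamma$, hold for all real-analytic functions on $X$ (Theorem \ref{thm_analytic}). If one simple closed geodesic has non-zero period, then a positive proportion of them do (Corollary \ref{cor_proportion}).
\item A non-zero regular eigenfunction for $\PSL_2\ZZ$ has only finitely many vanishing periods on each branch of the Markov tree. For each $s\notin\ZZ$, only finitely many zeta functions of Markov forms on a branch vanish at $s$ (Theorem \ref{thm_markov} and Corollary \ref{cor_zeta}).
\end{enumerate}
We do not treat simple closed geodesics in genus $0$. We also do not bound the number of exceptions in (1), and we do not prove that the proportion in (4) is one.

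We briefly review earlier work. S.~Katok (\cite{Katok}) showed that holomorphic cusp forms are determined by their periods along all closed geodesics. Constantinescu and Nordentoft (\cite{CN}) proved that a Hecke--Maass cusp form for $\PSL_2\ZZ$ has period zero along $O(e^L/L^{5/4})$ of the closed geodesics of length at most $L$. This is a set of density zero, but the bound far exceeds the number of Markov geodesics, which grows like $L^2$. Periods of modular functions along Markov geodesics were studied by Bengoechea and Imamo\u glu (\cite{BI}), and periods of Maass forms along geodesics that spiral into closed ones by Reznikov (\cite{Reznikov}).

Uniqueness theorems that use only some of the closed geodesics appear in \cite{GRH}, \cite{DMR} and \cite{Cantrell}. They concern smooth data, for which the union of the geodesics has to be dense in the surface. Simple closed geodesics are known to determine holomorphic quadratic differentials (Wolpert, \cite{Wolpert}) and, in genus at least $3$, Hitchin representations (Bridgeman, Canary and Labourie, \cite{BCL}). As far as we know, the question above was open even for the first non-constant eigenfunction of a closed surface.

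Several of our tools come from earlier work. Spaces defined by vanishing torus periods are analysed through their eigenforms in the theory of toroidal automorphic forms (\cite{Zagier}), and \cite{Lorscheid} combines this with a non-vanishing theorem for twists. There the periods are summed over a class group and the twists are quadratic characters. Asymptotic expansions along the curves $a^nb$ are used in \cite{BCL}. Proposition \ref{prop_laplace} is a linear analogue of the recovery of Birkhoff invariants from marked lengths in \cite{DKL}. Green's form is the basic tool of the theory of period functions (\cite{BLZ}), and the wave equation on the space of geodesics is familiar in integral geometry (see e.g.\ \cite{CLMMS}). The new step is in Sections \ref{section_primitive} and \ref{section_twists}. We realise all the periods $P_f(a^nb)$ as values of one solution of this wave equation, and use a scattering argument to show that infinitely many of them determine the $\iota$-even part of $f$.

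The paper has three parts. Part \ref{part_notation} fixes notation for periods (Section \ref{section_periods}) and for the space of geodesics (Section \ref{section_geodesics}).

Part \ref{part_twists} concerns one family of twists $a^nb$. In Section \ref{section_laplace}, we show that vanishing along the family forces all $\Delta^kf$ to have period zero along $a$. In Section \ref{section_primitive}, we construct the solution of the wave equation. In Section \ref{section_twists}, we prove the non-vanishing theorem.

Part \ref{part_kernels} contains the applications to simple closed geodesics (Section \ref{section_simple}), thin groups (Section \ref{section_thin}), analytic functions (Section \ref{section_analytic}) and Markov geodesics (Section \ref{section_markov}).

\part{Notations and Definitions}\label{part_notation}

\noindent
This part rewrites the periods of twists as integrals over geodesic segments and introduces Green's form. All functions are complex valued.

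\section{Periods and crossing pairs}\label{section_periods}

\begin{pg}
For a hyperbolic $\gamma\in\PSL_2\RR$, we denote its attracting and repelling fixed points by $\gamma^+$ and $\gamma^-$, and its translation length by $\ell(\gamma)$. Note that $P_f(\gamma^{-1})=P_f(\gamma)$. A \emph{half-turn} is a rotation by $\pi$ about a point of $\HH$. The product of the half-turns about two distinct points is hyperbolic. Its axis passes through both points, and its translation length is twice their distance.
\end{pg}

\begin{df}
A \emph{regular eigenfunction} is a smooth function $f$ on $\HH$, possibly zero, with $\Delta f=\lambda f$, where $\lambda\neq-m(m+1)$ for all integers $m\geq1$. It is real-analytic by ellipticity.

A \emph{crossing pair} is a pair $(a,b)$ of hyperbolic elements of $\PSL_2\RR$ whose axes meet in exactly one point of $\HH$. The half-turn $\iota$ about this point is the \emph{half-turn of the pair}.
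\end{df}

\begin{pg}\label{normal_form}
Let $(a,b)$ be a crossing pair. Then $\iota a\iota=a^{-1}$ and $\iota b\iota=b^{-1}$. The element $j=\iota b$ is the half-turn about a point $p$ on the axis of $b$ other than the crossing point. After conjugating by an isometry of $\HH$, which may reverse the orientation, we have
$$ a(z)=e^\ell z\quad(\ell>0),\qquad \iota(z)=-1/z,\qquad p=p_1+ip_2\quad(p_1>0). $$
We call this the \emph{normal form} of the pair. The element $a^n\iota$ is the half-turn about $q_n=ie^{n\ell/2}$. Thus $a^nb=(a^n\iota)j$ is hyperbolic, and its axis contains the segment $[p,q_n]$.
\end{pg}

\begin{lemma}\label{lemma_segment}
Let $f$ be continuous and invariant under $a$ and $b$. Then $f^+=\frac12(f+f\circ\iota)$ is invariant under $a$ and $\iota$, we have $P_{f^+}(a)=P_f(a)$, and
$$ P_f(a^nb)\ =\ 2\int_{[p,q_n]}f^+\,ds\qquad\text{for all }n\in\ZZ. $$
\end{lemma}

\begin{proof}
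The first two claims follow from $\iota a\iota=a^{-1}$. The segment from $p$ to $a^nb(p)=a^n\iota(p)$ is the union of $[p,q_n]$ and its image under $a^n\iota$. Since $f\circ a^n\iota=f\circ\iota$, the formula follows.
\end{proof}

\section{The space of geodesics}\label{section_geodesics}

\begin{pg}
Let $\cG$ be the space of oriented geodesics of $\HH$. We write $Q=(\xi,\eta)$ for the geodesic from $\xi$ to $\eta$, where $\xi\neq\eta$ lie in $\PP^1(\RR)$, and we put $\bar Q=(\eta,\xi)$. The coordinates $x=\xi$ and $y=1/\eta$ identify
$$ D\ =\ \{(x,y)\in\RR^2\mid xy<1\} $$
with an open subset of $\cG$. Its origin is the imaginary axis, oriented upwards. For a pair in normal form, the maps $Q\mapsto aQ$ and $Q\mapsto\iota\bar Q$ are
$$ (x,y)\longmapsto(e^\ell x,e^{-\ell}y)\qquad\text{and}\qquad(x,y)\longmapsto(-y,-x). $$
Both preserve $D$. Let $\Omega=\{x>0,\ y<0\}\subset D$ be the set of geodesics that cross the imaginary axis from right to left. If $Q\in\Omega$, then $\bar Q\in D$.

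The wave operator
$$ \Box\ =\ (\xi-\eta)^2\,\partial_\xi\partial_\eta\ =\ -(1-xy)^2\,\partial_x\partial_y $$
on $\cG$ commutes with $\PSL_2\RR$ and with $Q\mapsto\bar Q$.
\end{pg}

\begin{pg}\label{arc}
The geodesics through $p$ are $Q^\xi=(\xi,j\xi)$, where $j\xi=p_1-p_2^2/(\xi-p_1)$. In coordinates,
\begin{equation}\label{eq_arc}
x=\xi,\qquad y=\frac{\xi-p_1}{p_1\xi-|p|^2},\qquad 1-xy=\frac{|\xi-p|^2}{|p|^2-p_1\xi}.
\end{equation}
Put $\xi_*=|p|^2/p_1$. Then $\{Q^\xi\mid-\infty<\xi<\xi_*\}$ is a connected analytic arc in $D$. For $p_1<\xi<\xi_*$, the geodesic $Q^\xi$ lies in $\Omega$. Its reverse $Q^{j\xi}$ lies on the same arc, since $j\xi<0$.

Let $Q_n$ be the geodesic through $p$ and $q_n$, oriented from $p$ to $q_n$. Then $Q_n=Q^{\xi_n}$ for pairwise distinct $\xi_n\in(p_1,\xi_*)$, and $\xi_n\to p_1$ as $n\to+\infty$. So the $Q_n$ accumulate at an interior point of the arc.
\end{pg}

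\begin{pg}
Let $\sigma_Q(z)$ be the hyperbolic sine of the signed distance from $z$ to $Q$, taken positive to the right of $Q$. For $Q\in D$,
\begin{equation}\label{eq_sigma}
\sigma_Q(z)\ =\ \frac{(1+xy)\Re z-x-y|z|^2}{(1-xy)\Im z}.
\end{equation}
On functions of $\sigma=\sigma_Q(z)$, the Laplacian in $z$ acts as
$$ L\ =\ -(1+\sigma^2)\,\partial_\sigma^2-2\sigma\,\partial_\sigma. $$
The operator $\Box$ in $Q$ also acts as $L$. By invariance, it suffices to check this for $z=i$ and $Q\in D$. There $\sigma=-(x+y)/(1-xy)$, and
$$ (1-xy)^2\sigma_x\sigma_y=1+\sigma^2,\qquad(1-xy)^2\sigma_{xy}=2\sigma. $$

Given $\lambda\in\CC$, let $F$ be the solution of $LF=\lambda F$ with $F(0)=0$ and $F'(0)=1$. It is odd and real-analytic on $\RR$. The function $\Psi_Q(z)=F(\sigma_Q(z))$ satisfies $\Delta\Psi=\Box\Psi=\lambda\Psi$.
\end{pg}

\begin{pg}\label{green}
Let $\Delta f=\lambda f$. \emph{Green's form} $\omega_Q$ is the $1$-form on $\HH$ whose restriction to an oriented curve with right unit normal $\mathbf n$ is
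$$ (f\,\partial_{\mathbf n}\Psi_Q-\Psi_Q\,\partial_{\mathbf n}f)\,ds. $$
It is closed by Green's identity, and it is real-analytic in $(z,Q)$. The following properties are immediate.
\begin{enumerate}
\item The restriction of $\omega_Q$ to the oriented geodesic $Q$ is $f\,ds$.
\item We have $\omega_{\bar Q}=-\omega_Q$ and $\Box\,\omega_Q=\lambda\,\omega_Q$.
\item If $\gamma\in\PSL_2\RR$ and $f\circ\gamma=f$, then $\gamma^*\omega_{\gamma Q}=\omega_Q$.
\end{enumerate}
\end{pg}

\part{Periods of twists}\label{part_twists}

\noindent
In this part, $a$, $\iota$, $p$, $j$ and $q_n$ are as in paragraph \ref{normal_form}, except where an arbitrary crossing pair is specified. No discreteness is assumed.

\section{Twists and the Laplacian}\label{section_laplace}

\begin{prop}\label{prop_laplace}
Let $f$ be a smooth $a$-invariant function on $\HH$, and put $J(n)=\int_{[p,q_n]}f\,ds$. If $J(n)=0$ for infinitely many $n>0$, then $P_{\Delta^kf}(a)=0$ for all $k\geq0$.
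\end{prop}

\begin{proof}
The geodesic $(x,y)\in D$ has the unit speed parametrisation
$$ z(\tau)\ =\ e^\tau\,\frac{i+X}{1+iY},\qquad X=xe^{-\tau},\quad Y=ye^\tau. $$
Note that $\Re z/\Im z=(X+Y)/(1-XY)$. Put
$$ G(\tau,X,Y)\ =\ f\Bigl(e^\tau\,\frac{i+X}{1+iY}\Bigr). $$
This is smooth for $XY<1$ and $\ell$-periodic in $\tau$. Let $G_{mk}(\tau)$ be its Taylor coefficient of $X^mY^k$, and let $c_k$ be the mean value of $G_{kk}$. We first show that all $c_k$ vanish.

Let $(x,y)$ be the coordinates of $Q_n$, and put $T=n\ell/2$ and $\epsilon=e^{-T}$. At the point $q_n$ we have $X+Y=0$, hence $|z|=e^\tau$ and $\tau=T$. This gives $y=-x\epsilon^2$. By \eqref{eq_arc} and the implicit function theorem, $x$ is an analytic function of $\epsilon^2$ near $0$, with value $p_1$ at $0$. The parameter $\tau_0$ of the point $p$ is also analytic in $\epsilon^2$, since $e^{\tau_0}=|p-x|/|1-yp|$. We have
$$ J(n)\ =\ \int_{\tau_0}^TG(\tau,xe^{-\tau},ye^\tau)\,d\tau. $$
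On the range of integration, $X$ is positive and bounded, and $Y$ is negative and $O(\epsilon)$.

Fix $M\geq0$. By Taylor's theorem in $Y$ and then in $X$,
$$ G\ =\ \sum_{m,k\leq M}G_{mk}(\tau)X^mY^k\ +\ \sum_{k\leq M}R_k(\tau,X)X^{M+1}Y^k\ +\ O(|Y|^{M+1}), $$
where the $R_k$ are smooth and periodic in $\tau$. We integrate term by term, with $n$ restricted to one parity class.

The last term contributes $O(\epsilon^{M+1})$. The term with $R_k$ contributes
$$ x^{M+1}y^k\int_{\tau_0}^\infty e^{(k-M-1)\tau}R_k(\tau,xe^{-\tau})\,d\tau\ +\ O(\epsilon^{M+1}), $$
and the first summand is a smooth function of $\epsilon$.

For $m\neq k$, the function $e^{(k-m)\tau}G_{mk}(\tau)$ has a primitive $e^{(k-m)\tau}H_{mk}(\tau)$ with $H_{mk}$ smooth and $\ell$-periodic. The lower limit contributes a smooth function of $\epsilon$. The upper limit contributes $(-1)^k(x\epsilon)^{m+k}H_{mk}(T)$, where $H_{mk}(T)$ depends only on the parity of $n$. For $m=k$, the same holds, except that the primitive has the additional summand $c_k\tau$.

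Altogether, there is a polynomial $S$, depending on $M$ and on the parity class, such that
$$ J(n)\ =\ T\sum_{k\leq M}c_k\,(-x^2\epsilon^2)^k\ +\ S(\epsilon)\ +\ O(\epsilon^{M+1}). $$
Suppose that $k$ is the least index with $c_k\neq0$, and take $M=2k$. The first term is asymptotic to $c_k(-p_1^2)^k\epsilon^{2k}\log(1/\epsilon)$. If $S$ has a non-zero term of degree less than $2k$, then its lowest term dominates everything else. Otherwise the first term dominates. In both cases $J(n)\neq0$ for all large $n$ in the parity class. Since this holds for both classes, it contradicts the hypothesis. Thus all $c_k$ vanish.

Now put $\bar f(\sigma)=\ell^{-1}\int_0^\ell f(e^t(\sigma+i))\,dt$, and let $\sum d_m\sigma^m$ be its Taylor series at $0$. The mean of $G$ over $\tau$ is $\bar f\bigl((X+Y)/(1-XY)\bigr)$. Therefore $c_k$ equals $\binom{2k}kd_{2k}$ plus a linear combination of $d_0,d_2,\dotsc,d_{2k-2}$. By induction, the Taylor series of $\bar f$ is odd. Averaging over dilations commutes with $\Delta$, and $L$ preserves odd power series. Hence $P_{\Delta^kf}(a)=\ell\cdot(L^k\bar f)(0)=0$.
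\end{proof}

\begin{cor}\label{cor_laplace}
Let $(a,b)$ be any crossing pair, and let $f$ be a smooth function invariant under $a$ and $b$. If $P_f(a^nb)=0$ for infinitely many $n\in\ZZ$, then $P_{\Delta^kf}(a)=0$ for all $k\geq0$.
\end{cor}

\begin{proof}
Replacing $a$ by $a^{-1}$ if necessary, we may assume that infinitely many of these $n$ are positive. Bring the pair into normal form, and apply Lemma \ref{lemma_segment} and Proposition \ref{prop_laplace} to $f^+$. The claim follows since $\Delta^k(f^+)=(\Delta^kf)^+$.
\end{proof}

\section{An equivariant primitive of Green's form}\label{section_primitive}

\begin{lemma}\label{lemma_goursat}
Let $\varphi$ and $\psi$ be real-analytic on $\RR$ with $\varphi(0)=\psi(0)=0$. There is a unique real-analytic function $U$ on $D$ with $\Box U=\lambda U$, $U(x,0)=\varphi(x)$ and $U(0,y)=\psi(y)$.
\end{lemma}

\begin{proof}
This is the classical Goursat problem. The rectangle spanned by the origin and a point of $D$ lies in $D$. So the conditions are equivalent to
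$$ U(x,y)\ =\ \varphi(x)+\psi(y)-\lambda\int_0^x\!\!\int_0^y\frac{U(x',y')}{(1-x'y')^2}\,dy'\,dx'. $$
Given $(x_0,y_0)\in D$, choose convex complex neighbourhoods of the segments from $0$ to $x_0$ and from $0$ to $y_0$. Take them so thin that $\varphi$, $\psi$ and $(1-xy)^{-2}$ are holomorphic and bounded on their product. On this product, the $k$-th iterate of the integral operator sends a function bounded by $1$ to one bounded by $(C|xy|)^k/k!^2$. The Neumann series therefore converges to a holomorphic solution. The same estimate on real rectangles gives uniqueness, so these solutions agree on overlaps in $D$.
\end{proof}

\begin{prop}\label{prop_primitive}
Let $\Delta f=\lambda f$. Assume that $f$ is invariant under $a$ and $\iota$, and that $P_f(a)=0$. Then there is a real-analytic function $u(z,Q)$ on $\HH\times D$ with the following properties.
\begin{enumerate}
\item $d_zu(z,Q)=\omega_Q$.
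\item $\Box u=\lambda u$.
\item $u(az,aQ)=u(z,Q)$.
\item $u(\iota z,\iota\bar Q)=-u(z,Q)$.
\item $\int_{[p,q_n]}f\,ds=-u(p,Q_n)$ for all $n\in\ZZ$.
\end{enumerate}
\end{prop}

\begin{proof}
Put
$$ I(z,Q)=\int_i^z\omega_Q\qquad\text{and}\qquad A(Q)=\int_{a^{-1}(i)}^i\omega_Q. $$
By paragraph \ref{green}, both are real-analytic eigenfunctions of $\Box$ with eigenvalue $\lambda$, and
$$ I(az,aQ)=I(z,Q)+A(Q),\qquad A(0,0)=P_f(a)=0. $$
In the coordinates $(x,y)$, define
$$ \varphi(x)=-\sum_{k\geq1}A(e^{-k\ell}x,0),\qquad\psi(y)=\sum_{k\geq0}A(0,e^{-k\ell}y). $$
Since $A(0,0)=0$, these series converge geometrically on a thin convex complex neighbourhood of any interval $[-R,R]$. Thus $\varphi$ and $\psi$ are real-analytic and vanish at $0$. They satisfy
$$ \varphi(x)-\varphi(e^\ell x)=A(x,0),\qquad\psi(y)-\psi(e^{-\ell}y)=A(0,y). $$

Let $U$ be the function given by Lemma \ref{lemma_goursat}. Then $U(Q)-U(aQ)-A(Q)$ solves the Goursat problem with zero data, so it vanishes on $D$. Consequently $u_0(z,Q)=U(Q)+I(z,Q)$ satisfies (1)--(3). So does $u_1(z,Q)=-u_0(\iota z,\iota\bar Q)$, because $\iota^*\omega_{\iota\bar Q}=-\omega_Q$ and $\iota a=a^{-1}\iota$. Hence $u=\frac12(u_0+u_1)$ satisfies (1)--(4).

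The half-turn $a^n\iota$ fixes $q_n$ and sends $\bar Q_n$ to $Q_n$. By (3) and (4), this gives $u(q_n,Q_n)=-u(q_n,Q_n)=0$. Integrating (1) along $Q_n$ from $p$ to $q_n$ yields (5).
\end{proof}

\begin{pg}\label{def_W}
For $Q\in\Omega$, put
$$ W(Q)\ =\ u(z,Q)+u(z,\bar Q). $$
This does not depend on $z$, since $\omega_Q+\omega_{\bar Q}=0$. It is a real-analytic, $a$-invariant solution of $\Box W=\lambda W$.

On $\Omega$ we use the coordinates $(t,r)\in\RR^2$ given by $\xi=e^{t+r}$ and $\eta=-e^{t-r}$. In these coordinates, $W$ is $\ell$-periodic in $t$ and satisfies
\begin{equation}\label{eq_wave}
W_{rr}-W_{tt}\ =\ \frac{\lambda\,W}{\cosh^2r}.
\end{equation}
\end{pg}

\section{Non-vanishing for twists}\label{section_twists}

\noindent
In the next two lemmas, $f$ is a regular eigenfunction that satisfies the hypotheses of Proposition \ref{prop_primitive}, and $W$ is as in paragraph \ref{def_W}. The letter $\nu$ denotes a non-zero element of $(2\pi/\ell)\ZZ$.

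\begin{lemma}\label{lemma_scattering}
If $W(Q^\xi)=0$ for all $\xi\in(p_1,\xi_*)$, then $W$ is independent of $t$.
\end{lemma}

\begin{proof}
Put $V_\pm=W_r\pm W_t$, so that $V_+=2\xi\,\partial_\xi W$ and $V_-=-2\eta\,\partial_\eta W$. By \eqref{eq_wave},
\begin{equation}\label{eq_characteristics}
(\partial_r\mp\partial_t)V_\pm\ =\ \frac{\lambda\,W}{\cosh^2r}.
\end{equation}
Let $M(R)$ be the maximum of $|V_+|+|V_-|$ on $|r|\leq R$. It is finite by periodicity, and $|W|\leq C+RM(R)$ on this strip. Integrating \eqref{eq_characteristics} along the lines $t\pm r=\text{const}$ gives
$$ M(R)\ \leq\ C+C\int_0^R\frac{1+\rho M(\rho)}{\cosh^2\rho}\,d\rho. $$
By Gronwall's inequality, $V_+$ and $V_-$ are bounded. The right hand side of \eqref{eq_characteristics} is therefore $O\bigl((1+|r|)e^{-2|r|}\bigr)$. Hence there are continuous $\ell$-periodic functions $g_+$ and $g_-$ such that, uniformly in $t$,
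$$ V_-(t,r)\ =\ g_\pm(t-r)+o(1)\qquad\text{as }r\to\pm\infty. $$

The hypothesis says that $W$ vanishes at $(\xi,\eta)=(j\eta,\eta)$ for all $\eta<0$. Differentiating in $\eta$, we find that along this curve
$$ V_-\ =\ \frac{\eta\,j'(\eta)}{j\eta}\,V_+,\qquad j'(\eta)=\frac{p_2^2}{(\eta-p_1)^2},\qquad p_1<j\eta<\xi_*. $$
So $V_-\to0$ at both ends of the curve. As $\eta\to0$ we have $r\to+\infty$, and as $\eta\to-\infty$ we have $r\to-\infty$. In each case $t-r=\log|\eta|$ runs through a half-line. Since $g_+$ and $g_-$ are periodic, both are zero.

If $\lambda=0$, then $V_-$ is constant on the lines $t-r=\text{const}$, and so $V_-=0$. Thus $W$ is an analytic function of $\xi$ alone that vanishes on an interval, and $W=0$.

Let $\lambda\neq0$, and write the Fourier coefficient of $e^{i\nu t}$ in $W$ as $e^{i\nu r}w(r)$. The corresponding coefficient of $V_-$ is $e^{i\nu r}w'(r)$, so $w'(r)\to0$ as $r\to\pm\infty$. In the variable $\zeta=\tanh r$, equation \eqref{eq_wave} becomes
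$$ (1-\zeta^2)\,w_{\zeta\zeta}+2(i\nu-\zeta)\,w_\zeta\ =\ \lambda w. $$
The singular points $\pm1$ and $\infty$ are regular, and the exponents at $\pm1$ are $0$ and $\pm i\nu$. Near $\pm1$, we can therefore write
$$ w\ =\ w_1+c\,(1\mp\zeta)^{\pm i\nu}w_2 $$
with $w_1,w_2$ holomorphic and $w_2(\pm1)=1$. As $\nu$ is real, $|w'(r)|=|(1-\zeta^2)w_\zeta|$ tends to $2|c\nu|$. Thus $c=0$ at both points.

It follows that $w$ is an entire function of $\zeta$ of polynomial growth, i.e.\ a polynomial. If it were non-zero of degree $m\geq0$, its leading coefficient would give $\lambda=-m(m+1)$. This is excluded, so $w=0$.
\end{proof}

\begin{lemma}\label{lemma_injective}
If $W$ is independent of $t$, then $f=0$.
\end{lemma}

\begin{proof}
Let $\alpha(\tau)=f(ie^\tau)$ and $\beta(\tau)=\partial_{\mathbf n}f(ie^\tau)$ be the Cauchy data of $f$ on the imaginary axis. For $|\theta|<\pi$, let $Q(t,\theta)\in D$ be the geodesic with
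$$ x=e^t\tan(\theta/2),\qquad y=-e^{-t}\tan(\theta/2). $$
It passes through $ie^t$ at the angle $\theta$ to the axis. For $0<\theta<\pi$, it is the point $(t,r)$ of $\Omega$ with $e^r=\tan(\theta/2)$, and its reverse is $Q(t,\theta-\pi)$. Here $\partial_r=\sin\theta\,\partial_\theta$ and $\cosh r=1/\sin\theta$. By \eqref{eq_wave}, every analytic $\lambda$-eigenfunction of $\Box$ on $D$, read as a function of $(t,\theta)$, is annihilated by
$$ \cL\ =\ (\sin\theta\,\partial_\theta)^2-\partial_t^2-\lambda\sin^2\theta. $$
This holds first for $0<\theta<\pi$, and then for $|\theta|<\pi$ by analyticity.

By \eqref{eq_sigma}, at the point $ie^\tau$ we have $\sigma_{Q(t,\theta)}=\sin\theta\,\sinh(\tau-t)$ and $\partial_{\mathbf n}\sigma_{Q(t,\theta)}=\cos\theta$. So the restriction of $\omega_{Q(t,\theta)}$ to the imaginary axis is $K\,d\tau$, where
$$ K(\tau,t,\theta)\ =\ \alpha(\tau)F'(\sigma)\cos\theta-\beta(\tau)F(\sigma),\qquad\sigma=\sin\theta\,\sinh(\tau-t). $$
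Consider the analytic function
$$ v(t,\theta)\ =\ u\bigl(ie^t,Q(t,\theta)\bigr)\ =\ u\bigl(i,Q(t,\theta)\bigr)+\int_0^tK(\tau,t,\theta)\,d\tau. $$
It is $\ell$-periodic in $t$ by Proposition \ref{prop_primitive}\,(3). The operator $\cL$ annihilates the first summand, and it annihilates $K$ for each fixed $\tau$. Using $F(0)=F''(0)=0$ and $F'(0)=1$, we obtain
\begin{equation}\label{eq_v}
\cL v\ =\ -(2K_t+K_\tau)\big|_{\tau=t}\ =\ -\alpha'(t)\cos\theta-\beta(t)\sin\theta.
\end{equation}

Let $v_\nu(\theta)$, $\alpha_\nu$ and $\beta_\nu$ be the coefficients of $e^{i\nu t}$ in $v$, $\alpha$ and $\beta$. For $0<\theta<\pi$, the sum $v(t,\theta)+v(t,\theta-\pi)$ equals $W(Q(t,\theta))$, which is independent of $t$. Hence $v_\nu(\theta)=-v_\nu(\theta-\pi)$. The function $v_\nu$ therefore extends from $(-\pi,\pi)$ to an analytic function on $\RR$ that changes sign under translation by $\pi$. Consequently
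$$ v_\nu(\theta)\ =\ \sum_{m\text{ odd}}c_m\,e^{im\theta} $$
with exponentially decaying $c_m$. For odd $m$ with $|m|\geq3$, equation \eqref{eq_v} gives
\begin{multline*}
\bigl((m-2)(m-1)+\lambda\bigr)c_{m-2}+\bigl(4\nu^2-2m^2-2\lambda\bigr)c_m\\
+\bigl((m+2)(m+1)+\lambda\bigr)c_{m+2}\ =\ 0.
\end{multline*}
For $m\geq3$, the first coefficient is non-zero because $f$ is regular. Thus
$$ \begin{pmatrix}c_{m-2}\\c_m\end{pmatrix}=B_m\begin{pmatrix}c_m\\c_{m+2}\end{pmatrix},\qquad\text{where}\quad B_m\longrightarrow\begin{pmatrix}2&-1\\1&0\end{pmatrix}\quad\text{as }m\to\infty. $$
The limit has spectral radius $1$. So for every $\delta>0$, there is a norm on $\CC^2$ in which $\|B_m\|\leq1+\delta$ for all large $m$. Iterating the relation and using the exponential decay, we find $c_m=0$ for all $m\geq1$. The recurrence is symmetric under $m\mapsto-m$, so the same holds for $m\leq-1$.

Thus $v_\nu=0$, and \eqref{eq_v} yields $\alpha_\nu=\beta_\nu=0$ for every $\nu\neq0$. So $\alpha$ and $\beta$ are constant. We have $\alpha=0$ since $P_f(a)=0$. We have $\beta=0$ since $f\circ\iota=f$ implies $\beta(-\tau)=-\beta(\tau)$. An analytic solution of $\Delta f=\lambda f$ with zero Cauchy data on the axis is zero.
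\end{proof}

\begin{thm}\label{thm_twists}
Let $(a,b)$ be a crossing pair with half-turn $\iota$, and let $f$ be a regular eigenfunction invariant under $a$ and $b$. The following are equivalent.
\begin{enumerate}
\item $P_f(a^nb)=0$ for infinitely many $n\in\ZZ$.
\item $P_f(a^nb)=0$ for all $n\in\ZZ$.
\item $f\circ\iota=-f$.
\end{enumerate}
\end{thm}

\begin{proof}
By Lemma \ref{lemma_segment}, (3) implies (2), and (2) clearly implies (1).

Assume (1). After replacing $a$ by $a^{-1}$ if necessary, infinitely many of the $n$ are positive. Bring the pair into normal form. By Lemma \ref{lemma_segment}, we have $\int_{[p,q_n]}f^+\,ds=0$ for these $n$, and Proposition \ref{prop_laplace} gives $P_{f^+}(a)=0$. Let $u$ be the function that Proposition \ref{prop_primitive} associates to $f^+$.

The function $\xi\mapsto u(p,Q^\xi)$ is analytic on $(-\infty,\xi_*)$. It vanishes at infinitely many $\xi_n$, which accumulate at $p_1$, so it vanishes identically. By paragraph \ref{arc},
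$$ W(Q^\xi)\ =\ u(p,Q^\xi)+u(p,Q^{j\xi})\ =\ 0\qquad\text{for }p_1<\xi<\xi_*. $$
Lemmas \ref{lemma_scattering} and \ref{lemma_injective} now show that $f^+=0$, which is (3).
\end{proof}

\begin{rem}
Some condition on $\lambda$ is necessary. A non-zero weakly holomorphic modular form of weight $-2$ defines a $\PSL_2\ZZ$-invariant conformal vector field $Y$ on $\HH$ that is not a Killing field. Its divergence $f$ is non-zero and satisfies $\Delta f=-2f$. Along a unit speed geodesic $z(\tau)$, we have $f=2\frac d{d\tau}\langle Y,\dot z\rangle$. So all periods of $f$ vanish.
\end{rem}

\part{Functions with vanishing periods}\label{part_kernels}

\noindent
Theorem \ref{thm_twists} turns vanishing periods into symmetries. In this part, we apply it to many crossing pairs at once and obtain more symmetries than a non-zero function can have.

\section{Simple closed geodesics}\label{section_simple}

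\begin{pg}\label{topology}
Let $X=\Gamma\backslash\HH$, where $\Gamma\subset\PSL_2\RR$ is a torsion-free lattice. Assume that $X$ has type $(g,N)$ with $g\geq1$. We identify an essential simple closed curve with its geodesic representative, and we use the following standard facts (cf.\ \cite{FM}).

Let $T_\alpha$ be the Dehn twist about a simple closed geodesic $\alpha$. A simple closed geodesic is \emph{dual to $\alpha$} if it meets $\alpha$ exactly once. Dual curves exist if and only if $\alpha$ is non-separating, and they are themselves non-separating.

Suppose that $\delta$ is dual to each of the disjoint curves $\alpha_1,\dotsc,\alpha_k$. Let $b\in\Gamma$ represent $\delta$, and let $a_1,\dotsc,a_k$ generate the stabilisers of the lifts of $\alpha_1,\dotsc,\alpha_k$ that one period of the axis of $b$ crosses, in this order. Then $a_1^{n_1}\dotsm a_k^{n_k}b$ represents $T_{\alpha_1}^{\pm n_1}\dotsm T_{\alpha_k}^{\pm n_k}\delta$. The signs depend only on the choice of the generators.

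We call $X$ \emph{exceptional} if its type is $(1,1)$, $(1,2)$ or $(2,0)$. An exceptional surface has an orientation preserving isometric involution $h$, the \emph{hyperelliptic involution}, which maps every simple closed geodesic to itself (cf.\ \cite[\S3.4]{FM} and \cite{HS}).
\end{pg}

\begin{lemma}\label{lemma_curves}
Let $X$ be non-exceptional, and let $\alpha$ be a non-separating simple closed geodesic. There are a simple closed geodesic $\beta$ and infinitely many simple closed geodesics $\beta'$ such that $\alpha,\beta,\beta'$ are pairwise disjoint and have a common dual curve.
\end{lemma}

\begin{proof}
If $g\geq3$, choose $\beta$ such that $X\setminus(\alpha\cup\beta)$ is connected. This surface has positive genus, and we let $\beta'$ be any non-separating curve in it.

Otherwise $N\geq1$, and we choose $\beta$ such that $\alpha$ and $\beta$ bound a once-punctured annulus. Let $Y$ be the other component of $X\setminus(\alpha\cup\beta)$. If $g=2$, then $Y$ has genus $1$, and we let $\beta'$ be any non-separating curve in $Y$. If $g=1$, then $Y$ is an annulus with $N-1\geq2$ punctures. We let $\beta'$ be any curve that cuts $Y$ into two annuli, each with at least one puncture.

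In each case there are infinitely many $\beta'$. A common dual curve is obtained by joining $\alpha$ to $\beta$, $\beta$ to $\beta'$ and $\beta'$ to $\alpha$ by disjoint arcs in the complement of the three curves.
\end{proof}

\begin{thm}\label{thm_simple}
Let $f$ be a regular eigenfunction on $X$, and let $\alpha$ be a non-separating simple closed geodesic. Assume that for every $\delta$ dual to $\alpha$, the period of $f$ along $T_\alpha^n\delta$ vanishes for infinitely many $n\in\ZZ$. Then $f\circ h=-f$ if $X$ is exceptional, and $f=0$ otherwise.
\end{thm}

\begin{proof}
Let $X$ be exceptional, and let $\delta$ be dual to $\alpha$. Represent $\alpha$ and $\delta$ by a crossing pair $(a,b)$. The involution $h$ preserves both curves, so it fixes their only common point. Hence the half-turn $\iota$ of the pair is a lift of $h$. By Theorem \ref{thm_twists}, we have $f\circ h=-f$.

Now let $X$ be non-exceptional, and suppose that $f\neq0$. Then $f$ is not constant, since it has a vanishing period. The group
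$$ \Gamma_f\ =\ \{\gamma\in\PSL_2\RR\mid f\circ\gamma=\pm f\} $$
is closed and contains $\Gamma$. Its Lie algebra is stable under the Zariski dense group $\Gamma$, so it is $0$ or $\mathfrak{sl}_2\RR$. The latter would make $f$ constant. Thus $\Gamma_f$ is discrete, and the index $d=[\Gamma_f:\Gamma]$ is finite. We will show that $\ell(\beta')\leq d\,\ell(\beta)$ for all the curves of Lemma \ref{lemma_curves}. This is a contradiction, since $X$ has only finitely many closed geodesics of bounded length.

Let $b\in\Gamma$ represent a common dual curve of $\alpha,\beta,\beta'$. With the appropriate orientation, its axis crosses consecutively lifts $A$, $C$, $C'$ and $bA$ of $\alpha$, $\beta$, $\beta'$ and $\alpha$. Let $a$, $c$ and $c'$ generate the stabilisers of $A$, $C$ and $C'$ in $\Gamma$. Let
$$ H_A\ \supset\ H_C\ \supset\ H_{C'}\ \supset\ bH_A $$
be the closed half-planes in $\HH\cup\PP^1(\RR)$ that lie ahead of these lifts. Each is contained in the interior of the preceding one.

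For $m\geq1$, put $b_m=c^m(c')^mb$. Then $b_mH_A\subset c^mH_{C'}\subset H_C$. So $b_m$ is hyperbolic and its axis crosses $A$. Let $\iota_m$ be the half-turn of the crossing pair $(a,b_m)$. By paragraph \ref{topology}, the elements $a^nb_m$ represent the twists about $\alpha$ of a curve dual to $\alpha$. Theorem \ref{thm_twists} therefore gives $\iota_m\in\Gamma_f$.

Since $\iota_m$ preserves $A$ and inverts $b_m$, it maps $b_mA$ to $b_m^{-1}A$. As $m\to\infty$, the geodesic $b_mA\subset c^mH_{C'}$ shrinks to the point $c^+$. Similarly, $c^{-m}A$ lies outside $H_C$, and so
$$ b_m^{-1}A\ =\ b^{-1}(c')^{-m}(c^{-m}A) $$
shrinks to the point $b^{-1}((c')^-)$. Neither of these two points is an endpoint of $A$. If we take $A$ to be the imaginary axis, then $\iota_m(z)=-R_m/z$, and $R_m$ converges to $-c^+\cdot b^{-1}((c')^-)>0$. The limit $\iota$ of the $\iota_m$ lies in $\Gamma_f$ and maps $c^+$ to $b^{-1}((c')^-)$.

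Thus $\iota c\iota$ and $b^{-1}c'b$ are hyperbolic elements of the discrete group $\Gamma_f$ with a common fixed point. They therefore have the same axis. Let $\gamma_0$ generate the translations in $\Gamma_f$ along this axis. Then $\ell(\gamma_0)\leq\ell(c)$, and $\gamma_0^k\in\Gamma$ for some $k$ with $1\leq k\leq d$. As $b^{-1}c'b$ generates the stabiliser of the axis in $\Gamma$, we conclude that $\ell(c')\leq d\,\ell(c)$.
\end{proof}

A function that is odd under $h$ has period zero along every geodesic that $h$ preserves. Hence:

\begin{cor}\label{cor_simple}
For a regular eigenfunction $f$ on $X$, the following are equivalent.
\begin{enumerate}
\item The periods of $f$ along all simple closed geodesics vanish.
\item The periods of $f$ along all non-separating simple closed geodesics vanish.
\item Either $f=0$, or $X$ is exceptional and $f\circ h=-f$.\qed
\end{enumerate}
\end{cor}

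\section{Thin groups}\label{section_thin}

\begin{pg}\label{semigroup}
Let $(a,b)$ be a crossing pair, and let $\Sigma(a,b)$ be the semigroup of non-empty words in positive powers of $a$ and $b$. Take the axis of $a$ to be the imaginary axis, with $b^-<0<b^+$. Then $a$ preserves the arc $[0,\infty]$, and $b$ maps this arc into its interior. So every word that contains $b$ is hyperbolic and forms a crossing pair with $a$. In particular, every element of $\Sigma(a,b)$ forms a crossing pair with $a$ or with $b$.

Every non-elementary Fuchsian group contains a crossing pair, since the pairs $(\gamma^+,\gamma^-)$ of its hyperbolic elements are dense among all pairs of limit points.
\end{pg}

\begin{thm}\label{thm_thin}
Let $(a,b)$ be a crossing pair, and let $f$ be a regular eigenfunction invariant under $a$ and $b$. If $P_f(w)=0$ for all $w\in\Sigma(a,b)$, then $f=0$.
\end{thm}

\begin{proof}
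We use the coordinates of paragraph \ref{semigroup}. Let $w=b^mab^k$ with $m,k\geq1$. The half-turn of the pair $(a,w)$ exchanges $w^+$ and $w^-$, so it is $z\mapsto w^+w^-/z$. By Theorem \ref{thm_twists}, the function $f$ is odd under it.

Fix $k$ and let $m\to\infty$. Then $w^+\to b^+$ and $w^-\to\eta_k$, where $\eta_k=b^{-k}a^{-1}(b^-)$. By continuity,
$$ f(b^+\eta_k/z)\ =\ -f(z)\qquad\text{for all }k\geq1. $$
The point $a^{-1}(b^-)$ is not fixed by $b$. So the $\eta_k$ are pairwise distinct and converge to $b^-$. Composing two consecutive symmetries shows that $f$ is invariant under the dilations by $\eta_{k+1}/\eta_k$. These factors differ from $1$ and tend to $1$. Hence $f$ is invariant under all translations along the axis of $a$.

By symmetry, $f$ is also invariant under all translations along the axis of $b$. The two corresponding vector fields are linearly independent near the crossing point. Thus $f$ is constant there, and by analyticity everywhere. Since $P_f(a)=0$, the constant is zero.
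\end{proof}

\section{Real-analytic functions}\label{section_analytic}

\begin{pg}
In this section, $X=\Gamma\backslash\HH$ is closed and $f$ is a real-analytic function on $X$. Write $f=\sum_\lambda f_\lambda$, where $\lambda$ runs through the distinct eigenvalues of $\Delta$. As $\lambda\geq0$, every $f_\lambda$ is a regular eigenfunction. By \cite{Seeley}, the $L^2$-norms of the $f_\lambda$ decay exponentially in $\sqrt\lambda$. Together with the Sobolev inequality and Weyl's law, this gives
$$ \sum_\lambda\|f_\lambda\|_\infty\,e^{\rho\sqrt\lambda}\ <\ \infty\qquad\text{for some }\rho>0. $$
\end{pg}

\begin{lemma}\label{lemma_components}
Let $(a,b)$ be a crossing pair in $\Gamma$. If $P_f(a^nb)=0$ for infinitely many $n$, then $P_{f_\lambda}(a)=0$ for all $\lambda$.
\end{lemma}

\begin{proof}
The series $\Phi(t)=\sum_\lambda P_{f_\lambda}(a)\cos(t\sqrt\lambda)$ converges uniformly for $|\Im t|<\rho$. It is even, and $\Phi^{(2k)}(0)=(-1)^kP_{\Delta^kf}(a)=0$ by Corollary \ref{cor_laplace}. Hence $\Phi=0$. Averaging $\Phi(t)\cos(t\sqrt\lambda)$ over long real intervals gives $P_{f_\lambda}(a)=0$.
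\end{proof}

\begin{thm}\label{thm_analytic}
Let $f$ be a real-analytic function on a closed orientable hyperbolic surface $X=\Gamma\backslash\HH$ of genus $g$.
\begin{enumerate}
\item Assume that the periods of $f$ along all non-separating simple closed geodesics vanish. Then $f=0$ if $g\geq3$, and $f\circ h=-f$ if $g=2$.
\item Assume that $P_f(\gamma)=0$ for all hyperbolic elements $\gamma$ of a non-elementary subgroup of $\Gamma$. Then $f=0$.
\end{enumerate}
\end{thm}

\begin{proof}
In case (1), let $\alpha$ be non-separating and let $\delta$ be dual to $\alpha$. All the curves $T_\alpha^n\delta$ are simple and non-separating. By Lemma \ref{lemma_components}, every $f_\lambda$ has period zero along $\alpha$. As $\alpha$ is arbitrary, Corollary \ref{cor_simple} applies to every $f_\lambda$.

In case (2), choose a crossing pair $(a,b)$ in the subgroup. By paragraph \ref{semigroup}, every $w\in\Sigma(a,b)$ forms a crossing pair with some $w'\in\{a,b\}$, and $w^nw'\in\Sigma(a,b)$ for $n\geq0$. So $P_{f_\lambda}(w)=0$ by Lemma \ref{lemma_components}, and Theorem \ref{thm_thin} gives $f_\lambda=0$.
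\end{proof}

\begin{pg}\label{laminations}
Let $\ML$ be the space of measured geodesic laminations on $X$. It embeds continuously into the space of geodesic currents (\cite{Bonahon}). Thus the length $\ell$ and the period $P_f$ extend from simple closed geodesics to continuous functions on $\ML$ that are homogeneous of degree one. If $\delta$ is dual to $\alpha$, then $n^{-1}T_\alpha^n\delta\to\alpha$ in $\ML$ as $n\to+\infty$.

We recall a theorem of Mirzakhani (\cite{Mirzakhani}). Place the mass $R^{-(6g-6)}$ at $R^{-1}\alpha$ for every non-separating simple closed geodesic $\alpha$. As $R\to\infty$, these measures converge weakly to a positive multiple of the Thurston measure, which has full support. In particular, every non-empty open cone in $\ML$ contains a non-separating curve. The number of all simple closed geodesics of length at most $R$ is asymptotic to a positive multiple of $R^{6g-6}$.
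\end{pg}

\begin{cor}\label{cor_proportion}
Let $f\neq0$ be real-analytic on $X$, and assume $f\circ h\neq-f$ if $g=2$. Then $P_f$ is non-zero on an open and dense subset of $\ML$. There is a $c>0$ such that, for all large $R$, at least $cR^{6g-6}$ simple closed geodesics $\alpha$ of length at most $R$ satisfy $|P_f(\alpha)|>c\,\ell(\alpha)$.
\end{cor}

\begin{proof}
Suppose that $P_f$ vanishes on a non-empty open cone. If $\alpha$ is a non-separating curve in the cone and $\delta$ is dual to $\alpha$, then $T_\alpha^n\delta$ lies in the cone for large $n$. By Lemma \ref{lemma_components}, every $f_\lambda$ has period zero along all non-separating curves in the cone. So every $f_\lambda$ satisfies the hypothesis of Theorem \ref{thm_simple} for such an $\alpha$. This contradicts the assumption on $f$.

For small $c>0$, the open set $\{\ell<1,\ |P_f|>c\,\ell\}\subset\ML$ is therefore non-empty. The count follows from paragraph \ref{laminations}, after decreasing $c$.
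\end{proof}

\begin{rem}
Analyticity cannot be weakened to smoothness in Theorem \ref{thm_analytic}\,(1). By \cite{BS}, there is a smooth function $f\geq0$, not identically zero, that vanishes on all simple closed geodesics.
\end{rem}

\section{Markov geodesics}\label{section_markov}

\begin{pg}
Let $\Gamma'$ be the commutator subgroup of $\PSL_2\ZZ$. Then $\Gamma'\backslash\HH$ is a once-punctured torus, and its hyperelliptic involution is induced by $z\mapsto-1/z$. The \emph{Markov geodesics} are the images of its simple closed geodesics in the modular surface. Their traces are three times the Markov numbers (cf.\ \cite{Series}).

Let $(a,b)$ be a crossing pair in $\Gamma'$ that represents two dual simple closed geodesics. We call the sequence $(a^nb)_{n\in\ZZ}$ a \emph{branch of the Markov tree}. It corresponds to a chain of Markov triples with one fixed entry. For example,
$$ a=\begin{pmatrix}2&1\\1&1\end{pmatrix}\qquad\text{and}\qquad b=\begin{pmatrix}5&2\\2&1\end{pmatrix} $$
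give the Markov numbers $2,5,13,34,\dotsc$ for $n=0,1,2,3,\dotsc$.
\end{pg}

\begin{thm}\label{thm_markov}
Let $f\neq0$ be a regular eigenfunction invariant under $\PSL_2\ZZ$. On every branch of the Markov tree, $P_f(a^nb)\neq0$ for all but finitely many $n$.
\end{thm}

\begin{proof}
As in the proof of Theorem \ref{thm_simple}, the half-turn $\iota$ of $(a,b)$ lifts the hyperelliptic involution. So $\iota\in\PSL_2\ZZ$, and $f\circ\iota=f\neq-f$. Now apply Theorem \ref{thm_twists}.
\end{proof}

\begin{pg}
A hyperbolic $\gamma\in\SL_2\ZZ$ preserves the binary quadratic form $v\mapsto\det(v,\gamma v)$, whose discriminant is $D_\gamma=(\tr\gamma)^2-4$. The zeta function of this form is
$$ Z_\gamma(s)\ =\ \sum_{v\,\in\,\langle\gamma\rangle\backslash(\ZZ^2\setminus\{0\})}|\det(v,\gamma v)|^{-s}. $$
Let
$$ E^*(z,s)\ =\ \tfrac12\,\pi^{-s}\,\Gamma(s)\sum_{(m,k)\neq(0,0)}\frac{(\Im z)^s}{|mz+k|^{2s}} $$
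be the complete Eisenstein series. Hecke's formula (cf.\ \cite{Zagier}) states that
$$ P_{E^*(\cdot,s)}(\gamma)\ =\ \tfrac14\,\pi^{-s}\,D_\gamma^{s/2}\,\Gamma(s/2)^2\,Z_\gamma(s) $$
for $\Re s>1$, and for all $s$ by meromorphic continuation. For $s\notin\ZZ$, the function $E^*(\cdot,s)$ is a regular eigenfunction with eigenvalue $s(1-s)$. It is non-zero, because its first Fourier coefficient is a non-zero multiple of $\sqrt{\Im z}\,K_{s-1/2}(2\pi\Im z)$. Theorem \ref{thm_markov} therefore yields:
\end{pg}

\begin{cor}\label{cor_zeta}
Let $s\in\CC\setminus\ZZ$. On every branch of the Markov tree, $Z_{a^nb}(s)\neq0$ for all but finitely many $n$.\qed
\end{cor}

\begin{rem}
The corollary applies in particular to the non-trivial zeros of the Riemann zeta function. At such a zero, the sum of the periods of $E^*(\cdot,s)$ over all classes of a fixed discriminant vanishes (\cite{Zagier}). The summands that belong to the Markov forms on a branch are nevertheless non-zero, with finitely many exceptions.
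\end{rem}

\begin{thebibliography}{99}

\bibitem{BI}
Paloma Bengoechea and \"Ozlem Imamo\u glu.
\newblock Cycle integrals of modular functions, Markov geodesics and a conjecture of Kaneko.
\newblock {\em Algebra Number Theory}, 13(4):943--962, 2019.

\bibitem{BS}
Joan S. Birman and Caroline Series.
\newblock Geodesics with bounded intersection number on surfaces are sparsely distributed.
\newblock {\em Topology}, 24(2):217--225, 1985.

\bibitem{Bonahon}
Francis Bonahon.
\newblock The geometry of Teichm\"uller space via geodesic currents.
\newblock {\em Invent. Math.}, 92(1):139--162, 1988.

\bibitem{BCL}
Martin Bridgeman, Richard Canary, and Fran\c cois Labourie.
\newblock Simple length rigidity for Hitchin representations.
\newblock {\em Adv. Math.}, 360, 2020. {\tt arXiv:1703.07336}.

\bibitem{BLZ}
Roelof Bruggeman, John Lewis, and Don Zagier.
\newblock Period functions for Maass wave forms and cohomology.
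\newblock {\em Mem. Amer. Math. Soc.}, 237(1118), 2015.

\bibitem{Cantrell}
Stephen Cantrell.
\newblock Quantitative spectral rigidity for negatively curved manifolds and Outer Space.
\newblock Preprint, {\tt arXiv:2611.00285}, 2026.

\bibitem{CN}
Petru Constantinescu and Asbj{\o}rn Christian Nordentoft.
\newblock Non-vanishing of geodesic periods of automorphic forms.
\newblock {\tt arXiv:2404.12982}, 2024.

\bibitem{CLMMS}
Bart{\l}omiej Czech, Lampros Lamprou, Samuel McCandlish, Benjamin Mosk, and James Sully.
\newblock A stereoscopic look into the bulk.
\newblock {\em J. High Energy Phys.}, 2016(7):129, 2016.

\bibitem{DKL}
Jacopo De Simoi, Vadim Kaloshin, and Martin Leguil.
\newblock Marked length spectral determination of analytic chaotic billiards with axial symmetries.
\newblock {\em Invent. Math.}, 233:829--901, 2023.

\bibitem{DMR}
Caleb Dilsavor and James Marshall Reber.
\newblock A positive proportion Livshits theorem.
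\newblock {\em Proc. Amer. Math. Soc.}, 152, 2024.

\bibitem{FM}
Benson Farb and Dan Margalit.
\newblock {\em A primer on mapping class groups}.
\newblock Princeton University Press, Princeton, NJ, 2012.

\bibitem{GRH}
Andrey Gogolev and Federico Rodriguez Hertz.
\newblock Abelian Livshits theorems and geometric applications.
\newblock {\tt arXiv:2004.14431}, 2020.

\bibitem{GK}
Victor Guillemin and David Kazhdan.
\newblock Some inverse spectral results for negatively curved $2$-manifolds.
\newblock {\em Topology}, 19(3):301--312, 1980.

\bibitem{HS}
Andrew Haas and Perry Susskind.
\newblock The geometry of the hyperelliptic involution in genus two.
\newblock {\em Proc. Amer. Math. Soc.}, 105(1):159--165, 1989.

\bibitem{Katok}
Svetlana Katok.
\newblock Closed geodesics, periods and arithmetic of modular forms.
\newblock {\em Invent. Math.}, 80(3):469--480, 1985.

\bibitem{Lorscheid}
Oliver Lorscheid.
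\newblock Toroidal automorphic forms for function fields.
\newblock {\em Israel J. Math.}, 194:555--596, 2013.

\bibitem{Mirzakhani}
Maryam Mirzakhani.
\newblock Growth of the number of simple closed geodesics on hyperbolic surfaces.
\newblock {\em Ann. of Math. (2)}, 168(1):97--125, 2008.

\bibitem{Reznikov}
Andre Reznikov.
\newblock Limiting cycles and periods of Maass forms.
\newblock {\tt arXiv:1704.00627}, 2017.

\bibitem{Seeley}
Robert T. Seeley.
\newblock Eigenfunction expansions of analytic functions.
\newblock {\em Proc. Amer. Math. Soc.}, 21:734--738, 1969.

\bibitem{Series}
Caroline Series.
\newblock The geometry of Markoff numbers.
\newblock {\em Math. Intelligencer}, 7(3):20--29, 1985.

\bibitem{Wolpert}
Scott Wolpert.
\newblock The Fenchel--Nielsen deformation.
\newblock {\em Ann. of Math. (2)}, 115(3):501--528, 1982.

\bibitem{Zagier}
Don Zagier.
\newblock Eisenstein series and the Riemann zeta function.
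\newblock In {\em Automorphic forms, representation theory and arithmetic (Bombay, 1979)}, pages 275--301. Tata Inst. Fundamental Res., Bombay, 1981.

\end{thebibliography}

\end{document}
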